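\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\newtheorem{comments}[thm]{Comments}

\newcommand{\cO}{\mathcal O}
\newcommand{\bP}{\mathbf P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title{Local Picard schemes in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the local Picard scheme of a complete normal local ring with perfect residue field of characteristic $p$, as a perfect group scheme. In mixed characteristic this solves a problem of Grothendieck. More generally, for a ring of depth $\geq 2$ the local Picard functor is representable iff the punctured spectrum is punctually seminormal at its closed points. Resolution of singularities is needed only for surfaces.
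\end{abstract}

\maketitle

\begin{defn}\label{functor.defn}
Let $k$ be a perfect field of characteristic $p>0$ and $W:=W(k)$ its ring of Witt vectors. Let $(R,\fm)$ be a complete Noetherian local ring with residue field $k$, and set $U:=\Spec R\setminus\{\fm\}$. Then $R$ is canonically a $W$-algebra; it need not be flat. For a flat $W$-algebra $\Lambda$ and a perfect $k$-algebra $A$ set
$$
R_\Lambda:=\varprojlim\, (R/\fm^n)\otimes_W\Lambda
\quad\mbox{and}\quad R_A:=R_{W(A)}.
$$
For an $R$-algebra $B$ write $U_B:=U\times_R\Spec B$. For $B=R_\Lambda$ and $B=R_A$ we shorten this to $U_\Lambda$ and $U_A$.

The {\it local Picard functor} $\bP_R$ is the \'etale sheaf on perfect $k$-algebras associated to
$$
A\mapsto \Pic(U_A).
$$
Thus $\bP_R(K)=\Pic(U_K)$ for every algebraically closed field $K\supset k$.

A {\it pfp scheme} is the perfection of a separated $k$-scheme of finite type. A {\it perfect locally algebraic group} is a group scheme over $k$ that is covered by open pfp subschemes.
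\end{defn}

\begin{defn}\label{psn.defn}
Following \cite{Kol16a}, a {\it punctual modification} of a Noetherian local ring $\cO$ of positive dimension is a finite $\cO$-algebra $\cO'$ that agrees with $\cO$ over the punctured spectrum and has no nonzero submodule of finite length. We call $\cO$ {\it punctually normal} if always $\cO'=\cO$. It is {\it punctually seminormal} if $\cO'=\cO$ whenever $\cO'$ is local with the same residue field. The latter holds if $\cO$ is seminormal, and also if $\depth \cO\geq 2$.
\end{defn}

\begin{thm}\label{main.thm}
Assume that $\depth R\geq 2$. The following are equivalent.
\begin{enumerate}
\item $\bP_R$ is represented by a perfect scheme.
\item $\bP_R$ is represented by a perfect locally algebraic group.
\item $U$ is punctually seminormal at every closed point.
\end{enumerate}
If $H^1(U,\cO_U)$ has finite length, then these hold and
$$
\dim \bP_R\leq \length H^1(U,\cO_U).
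$$
\end{thm}

\begin{cor}\label{main.cor} Let $R$ be as in Definition \ref{functor.defn}.
\begin{enumerate}
\item If $R$ is normal and $\dim R\geq 2$, then $\bP_R$ is a perfect locally algebraic group. If also $\dim R\geq 3$, then $\dim\bP_R\leq \length H^2_\fm(R)$.
\item If $R$ is $S_2$ and of pure dimension $2$, then $\bP_R$ is representable iff $R$ is seminormal.
\item If $\depth R\geq 3$ and $k\subset K$ are algebraically closed, then $\Pic(U)=\Pic(U_K)$.
\end{enumerate}
\end{cor}

\begin{comments}\label{comments}
Grothendieck asked for an algebraic, or at least pro-algebraic, group structure on $\Pic(U)$ in \cite[XIII.5]{SGA2}. He anticipated that, without a coefficient field, one might only get quasi-algebraic groups in the sense of Serre \cite{Ser60}, that is, perfect groups. Theorem \ref{main.thm} gives such a structure for every normal $R$, and a single group suffices. The proof has the following steps.
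\begin{itemize}
\item Every family of line bundles comes, generically, from a family over a smooth formal $W$-scheme (Corollary \ref{models.cor}).
\item The locus where a family is trivial is closed (Theorem \ref{closed.thm}).
\item Formal families are induced from a single one (Proposition \ref{versal.prop}). This bounds the number of moduli (Proposition \ref{dim.prop}), replacing the tangent space, which perfect rings do not see.
\item A closed unit section and a bound on the number of moduli imply representability (Theorem \ref{criterion.thm}).
\item Such a bound exists exactly when (\ref{main.thm}.3) holds (Propositions \ref{bounded.prop} and \ref{unbounded.prop}).
\end{itemize}

(\ref{comments}.1) Normal complex surfaces were treated by Mumford \cite{Mum61}. When $R$ contains a field, $\depth R\geq 2$ and $H^1(U,\cO_U)$ has finite length, the local Picard scheme was constructed by Boutot \cite{Bou78}. He uses Henselizations in place of completions, so, in characteristic $p$, Proposition \ref{approx.prop} identifies $\bP_R$ with the perfection of his scheme.

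In mixed characteristic, Lipman constructed Picard schemes of proper schemes over Artin rings \cite{Lip74,Lip76}. Applied to a resolution, they give the group structure for normal surfaces; see \cite{Suz22} for recent applications. In dimensions $\geq 3$ we know of no earlier construction in mixed characteristic that does not assume a resolution.

(\ref{comments}.2) Koll\'ar conjectured that an $S_2$ surface has a finite dimensional local Picard group iff it is seminormal \cite[Conj.92]{Kol16b}. Corollary \ref{main.cor}.2 proves this for complete local rings of residue characteristic $p$, in the category of perfect groups. We do not treat residue characteristic $0$.

(\ref{comments}.3) For the group $\Pic(U)$, the depth assumption is harmless. Remove the isolated points of $U$ and divide $\cO_U$ by the sections with finite support. This does not change $\Pic(U)$. The ring of functions of the new scheme is finite over $R$ by \cite[Cor.26]{Kol16a}, and it is a product of complete local rings of depth $\geq 2$.

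From now on we assume that $\depth R\geq 2$. The quoted results on perfect schemes and on punctual normality are stated in Sections \ref{perf.sec}--\ref{punct.sec}.
\end{comments}

\section{Approximation}

\begin{say}\label{flat.say}
The completion of a flat $R$-algebra along an ideal of $R$ is flat, and its formation commutes with tensoring by finite $R$-modules \cite[Tag 0912]{Stacks}. Thus $R_\Lambda$ is $\fm$-adically complete and flat over $R$, with $R_\Lambda/\fm R_\Lambda=\Lambda/p\Lambda$. It is Noetherian if $\Lambda/p\Lambda$ is.

Let $B$ be a flat $R$-algebra. Since $\depth R\geq 2$, we have $H^0(U_B,\cO)=B$. For a line bundle $L$ on $U_B$, the module $M(L):=H^0(U_B,L)$ commutes with flat base change, and $L$ is trivial iff $M(L)$ is free of rank 1. If $B$ is Noetherian then $M(L)$ is finite, being the dual of any coherent extension of $L^{-1}$. So triviality descends along flat local homomorphisms of Noetherian local rings that are flat over $R$. This applies to $R_K\to R_{K'}$ for any extension $K\subset K'$ of perfect fields.
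\end{say}

\begin{lem}\label{triv.lem}
Let $B$ be a flat $R$-algebra and $L$ a line bundle on $U_B$. Set $C(L):=\bigoplus_{n\in\bZ}H^0(U_B,L^n)$. If $B'$ is any $B$-algebra that is flat over $R$, then the trivializations of $L$ on $U_{B'}$ correspond bijectively to the $B$-algebra homomorphisms $C(L)\to B'$.
\end{lem}

Proof. View $C(L)$ and $B'$ as quasi-coherent algebras on $\Spec B$. By (\ref{flat.say}), $B'$ is the push-forward of its restriction to $U_B$. So homomorphisms $C(L)\to B'$ are the same as homomorphisms $\bigoplus_n L^n\to B'|_{U_B}$, and these are the trivializations. \qed
\medskip

The next result is of the type proved in \cite{Elk73}, \cite[Sec.5.4]{GR03} and \cite[Sec.2]{BC22}.

\begin{prop}\label{approx.prop}
Let $B$ be a flat $R$-algebra that is Henselian along $\fm B$, with $\fm$-adic completion $\hat B$. Then $\Pic(U_B)\to\Pic(U_{\hat B})$ is bijective.
\end{prop}

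Proof. Choose generators of $\fm$ that are non-zerodivisors. By (\ref{flat.say}) we can complete along one generator at a time, and the intermediate rings are again flat and Henselian along $\fm$. So we may instead take $\hat B$ to be the $f$-adic completion, for a non-zerodivisor $f\in\fm$.

For a Henselian pair $(B,fB)$ with $f$ a non-zerodivisor, base change from $B[1/f]$ to $\hat B[1/f]$ is bijective on isomorphism classes of finite projective modules \cite[Sec.5.4]{GR03}, hence on Picard groups. Gluing along $f=0$ as in \cite{BL95} gives the exact sequence
\begin{multline*}
\hat B^\times\times B[1/f]^\times\stackrel{\alpha}{\to}\hat B[1/f]^\times\to \Pic(U_B)\\
\to\Pic(U_{\hat B})\times\Pic\bigl(B[1/f]\bigr)\to\Pic\bigl(\hat B[1/f]\bigr).
\end{multline*}
It remains to see that $\alpha$ is onto. Given a unit $u$ of $\hat B[1/f]$, by density there are $v,v'\in B[1/f]$ with $v\in u(1+f\hat B)$ and $v'\in u^{-1}(1+f\hat B)$. Then $vv'\in 1+fB\subset B^\times$. So $v$ is a unit of $B[1/f]$ and $u\in v\hat B^\times$. \qed

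\begin{say}[Charts]\label{chart.say}
A {\it chart} is the perfection $A$ of a domain $A_0$ that is \'etale over $k[t_1,\dots,t_d]$. Let $\Lambda_i$ be the $p$-adically complete \'etale lift of $A_0^{1/p^i}$ over $W[t_1^{1/p^i},\dots,t_d^{1/p^i}]$. Sending the $t_j^{1/p^i}$ to their Teichm\"uller representatives gives compatible maps $\Lambda_i\to W(A)$. These identify $W(A)$ with the $p$-adic completion of $\varinjlim\Lambda_i$.
\end{say}

\begin{cor}\label{models.cor}
The functors $A\mapsto\Pic(U_A)$ and $\bP_R$ commute with filtered colimits. If $A$ is a chart, then $\Pic(U_A)=\varinjlim\Pic(U_{\Lambda_i})$.
\end{cor}

Proof. A filtered colimit of complete flat $R$-algebras is flat and Henselian along $\fm$. Apply (\ref{approx.prop}) to $\varinjlim R_{A_i}$ and to $\varinjlim R_{\Lambda_i}$. \'Etale sheafification preserves commutation with filtered colimits. \qed
\medskip

So a line bundle over a chart descends to some $U_{\Lambda_i}$. We then write $\Lambda$ for $\Lambda_i$, rename the $t_j^{1/p^i}$ as $t_j$, and call the result a {\it smooth model} of the line bundle.

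\section{The trivial locus}

The first lemma is a form of the Ramanujam--Samuel theorem, with the classical proof; cf.\ \cite[IV.21.14]{EGA} and \cite{Bou78}.

\begin{lem}\label{RS.lem}
Let $B=R[[t_1,\dots,t_d]]$ and let $L$ be a line bundle on $U_B$. If $M(L)$ is free at the prime $\fm B$, then $L$ is trivial.
\end{lem}

Proof. We may assume that $d\geq 1$. Pick $s\in M(L)$ that generates at $\fm B$, and $w\notin\fm B$ that kills $M(L)/Bs$. After a change of coordinates and multiplication by a unit, $w$ is a Weierstrass polynomial in $t_d$ over $B':=R[[t_1,\dots,t_{d-1}]]$. The zero scheme $D\subset U_B$ of $s$ is contained in $(w=0)$. So $D$ is finite over $U_{B'}$, and it is a closed subscheme of $U_{B'}\times\mathbb A^1$.

The fibers of $\Spec B\to\Spec B'$ are integral and $w$ is nonzero on each of them. Thus $D$ is a relative Cartier divisor, hence flat over $U_{B'}$. Therefore $D\subset U_{B'}\times\mathbb A^1$ is defined by the characteristic polynomial $q$ of $t_d$ acting on $\cO_D$. Its coefficients lie in $H^0(U_{B'},\cO)=B'$, and $q$ divides $w$. The ideal of $D$ in $U_B$ is then $(q,w)=(q)$, so $L\cong\cO(D)$ is trivial. \qed

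\begin{lem}\label{generic.lem}
Let $A$ be a chart with fraction field $K$, and $L$ a line bundle on $U_A$. If $L$ is trivial on $U_K$, then it is trivial Zariski locally on $\Spec A$.
\end{lem}

Proof. Replace $L$ by a smooth model over $B=R_\Lambda$. The map $B_{\fm B}\to R_K$ is local and flat, so $M(L)$ is free at $\fm B$. The maximal ideals of $B$ correspond to the closed points $x$ of $\Spec\Lambda/p\Lambda$, and the completion at $x$ is a power series ring over $R_{k(x)}$. By (\ref{RS.lem}), $M(L)$ is an invertible $B$-module. Over an $\fm$-adically complete ring, an invertible module is free as soon as it is free modulo $\fm$. This holds Zariski locally on $\Spec A$. \qed
\medskip

For rings containing a field, the next theorem is due to Boutot. Passing from smooth to arbitrary bases by alterations and descent follows a method of \cite{BS17}.

\begin{thm}\label{closed.thm}
Let $T$ be a pfp scheme and $f\in\bP_R(T)$. Then $f^{-1}(0)$ is a closed subscheme of $T$. If $f=0$ and $f$ is given by a line bundle, then this bundle is trivial Zariski locally on $T$.
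\end{thm}

Proof. The first claim is \'etale local, so let $T=\Spec A$ and let $f$ be given by $L$. Let $Z$ be the set of points $z\in T$ such that $L$ is trivial on $U_{k(z)}$. For a perfect $A$-algebra $A'$, let $Y(A')$ be the set of trivializations of $L$ on $U_{A'}$.

Each $R/\fm^n$ is a finite sum of modules $W/p^r$, so $A'\mapsto R_{A'}$ is represented by an infinite dimensional perfect affine space. By (\ref{triv.lem}), $Y(A')$ is the set of $R_A$-algebra maps $C(L)\to R_{A'}$. Choosing a presentation of $C(L)$ shows that $Y$ is an affine perfect scheme over $T$. Its image is $Z$ by (\ref{flat.say}).

Let $z\in Z$. By \cite{dJ96} there is a proper surjection $T'\to\overline{\{z\}}$, where $T'$ is the perfection of a smooth variety. By (\ref{generic.lem}), $L$ is locally trivial on $T'$, so $\overline{\{z\}}\subset Z$. The image of an affine scheme is closed if it is stable under specialization \cite[Tag 00HY]{Stacks}. Thus $Z$ is closed; give it the reduced structure.

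Applying the same argument to the generic points of $Z$ gives a $v$-cover of $Z$ over which $Y$ has a section. So $Y_Z$ is a $v$-torsor under
$$
G=\varprojlim G_n,\quad\mbox{where}\quad G_n(A'):=(R_{A'}/\fm^nR_{A'})^\times.
$$
Here $G_1=\mathbb G_m$, and $G_{n+1}\to G_n$ is onto with kernel a power of $\mathbb G_a$. By (\ref{perf.say}.1), the induced $G_1$-torsor has sections on an affine open cover of $Z$, and these lift successively to all the induced $G_n$-torsors. Hence $L$ is Zariski locally trivial on $Z$.

Conversely, if $L$ is \'etale locally trivial over $A'$, then $\Spec A'$ maps into $Z$ by (\ref{flat.say}). It factors through $Z$ since $A'$ is reduced. \qed

\section{Formal families}

In this section and the next two, $k$ is algebraically closed. We use a small part of Cartier's theory of curves, applied to the formal Picard group as in \cite{AM77}.

\begin{say}\label{formal.say}
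Let $X$ be a separated Noetherian $W$-scheme with a fixed finite affine cover, and set $H:=H^1(X,\cO_X)$. For variables $t=(t_1,\dots,t_d)$, let $E(t)$ be the first \v{C}ech cohomology group of the cover with values in the multiplicative groups $1+(t)\cO_X[[t]]$. We write $E(t)$ additively. Substituting for $t$ power series over $W$ without constant term induces homomorphisms between these groups.

A class has {\it order $\geq n$} if it is represented by a cocycle that is $\equiv 1\bmod (t)^n$. The degree $n$ part of this cocycle gives a form of degree $n$ with coefficients in $H$, the {\it leading form}.

The leading form depends only on the class. Indeed, suppose that two such cocycles differ by the coboundary of $b$. Then $b\bmod (t)^n$ is a polynomial with coefficients in $H^0(X,\cO_X)$. Dividing by it, we may assume that $b\equiv 1\bmod (t)^n$.

The leading form vanishes iff the class has order $\geq n+1$. A class that has order $\geq n$ for every $n$ is zero, since the successive corrections converge.

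Let $H'\subset H$ be the set of those $h$ for which $hs$ is the degree 1 leading form of a class in $E(s)$, where $s$ is a single variable. It is a $W$-submodule.
\end{say}

\begin{lem}\label{leading.lem}
The coefficients of every leading form lie in $H'$.
\end{lem}

Proof. Start with one variable, and let $\epsilon$ be the Artin--Hasse exponential. Over a $\bZ_{(p)}$-algebra, every series $u$ with constant term 1 is uniquely a product $\prod_{j\geq1}\epsilon(c_js^j)$. For $m$ prime to $p$, the map $u\mapsto(c_m,c_{mp},c_{mp^2},\dots)$ is a homomorphism to the Witt vectors, and these maps give a product decomposition \cite[Chap.V]{Ser59}. The Verschiebung is injective and additive. Hence, on the subgroup of series $u\equiv1\bmod s^n$, the formula
$$
\Theta_n(u):=\textstyle\prod_{i\geq 0}\epsilon\bigl(c_{np^i}s^{p^i}\bigr)
$$
defines a functorial homomorphism. It sends $1+cs^n+\cdots$ to $1+cs+\cdots$. Applying $\Theta_n$ to a cocycle proves the claim.

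In general, let $\sum h_\alpha t^\alpha$ be a leading form. Substituting $t_j=c_js$ shows that $\sum c^\alpha h_\alpha\in H'$ for all $c\in W^d$. As $k$ is infinite, Vandermonde's determinant gives $h_\alpha\in H'$. \qed

\begin{prop}\label{versal.prop}
Assume that $H'\cong\bigoplus_{i=1}^g W/p^{a_i}$. Let $\Delta$ be the diagonal matrix with entries $p^{a_i}$, and set $a:=\max(0,a_1,\dots,a_g)$ and $s=(s_1,\dots,s_g)$. There are $e\in E(s)$ and $\rho\in (s)W[[s]]^{\oplus g}$ with the following properties.
\begin{enumerate}
\item Every class in $E(t)$ equals $e(\lambda)$ for some $\lambda\in(t)W[[t]]^{\oplus g}$.
\item $e(\rho)=0$ and $\rho\equiv\Delta s\bmod(s)^2$.
\item If $J$ is the Jacobian matrix of $\rho$, then $p^aJ^{-1}$ has entries in $W[[s]]$.
\end{enumerate}
\end{prop}

Proof. Let $h_i$ generate the $i$th summand. Choose one-variable classes $e_i$ with leading forms $h_is_i$ and set $e:=\sum e_i(s_i)$. If $\lambda\equiv\lambda'\bmod(t)^n$, then $e(\lambda)-e(\lambda')$ has order $\geq n$, and its leading form is
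$$
\textstyle\sum_i h_i\cdot(\mbox{degree $n$ part of }\lambda_i-\lambda'_i).
\eqno{(\ref{versal.prop}.4)}
$$
Suppose that $\xi-e(\lambda)$ has order $\geq n$. By (\ref{leading.lem}) and (\ref{versal.prop}.4), we can raise its order by changing $\lambda$ in degree $n$. Passing to the limit proves (1). The same process, with $\xi=0$ and initial value $\Delta s$, gives (2). With $\xi=e(s)+e(s')$ and initial value $s+s'$, it gives $\mu(s,s')=s+s'+\cdots$ such that $e(\mu)=e(s)+e(s')$.

Next we show that every $\lambda$ with $e(\lambda)=0$ has the form $\rho(\nu)$. If $\lambda\equiv\rho(\nu)\bmod(t)^n$, then by (\ref{versal.prop}.4) the degree $n$ part of $\lambda-\rho(\nu)$ is $\Delta q$, for a vector $q$ of forms. Replace $\nu$ by $\nu+q$ and continue.

In particular, there is a $\nu(s,s')$ such that
$$
\mu\bigl(\rho(s),\rho(s')\bigr)=\rho\bigl(\nu(s,s')\bigr).
$$
Comparing linear terms gives $\nu=s+s'+\cdots$. Differentiating with respect to $s'$ at $s'=0$, we get
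$$
\partial_2\mu\bigl(\rho(s),0\bigr)\cdot\Delta=J\bigl(\nu(s,0)\bigr)\cdot\partial_2\nu(s,0).
$$
The two matrices of partial derivatives $\partial_2$ are invertible, and $s\mapsto\nu(s,0)$ is an automorphism of $W[[s]]$. So $J$ differs from $\Delta$ by invertible factors on both sides, which proves (3). \qed

\section{The number of moduli}

\begin{defn}\label{moduli.defn}
A sheaf $F$ on perfect $k$-algebras has {\it at most $D$ moduli} if $\dim T\leq D$ for every pfp scheme $T$ that admits a map $T\to F$ with finite fibers on $k$-points.
\end{defn}

\begin{prop}\label{dim.prop}
Let $X$ be a separated $R$-scheme of finite type that contains $U$ as an open subscheme. Assume that
\begin{enumerate}
\item $H^1(X,\cO_X)$ has finite length $\ell$, and
\item for every $d$, each line bundle on $U_{R[[t_1,\dots,t_d]]}$ extends to $X_{R[[t_1,\dots,t_d]]}$.
\end{enumerate}
Then $\bP_R$ has at most $\ell$ moduli.
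\end{prop}

The use of the Jacobian below is modeled on the change of variables formula for arc spaces \cite{DL99}.
\medskip

Proof. Suppose that $f:T\to\bP_R$ has finite fibers and $d:=\dim T>\ell$. Passing to an \'etale neighborhood of a general point $o$, we may assume that $T=\Spec A$ is a chart whose coordinates vanish at $o$, and that $f$ is given by a line bundle $L$. After a translation, $f(o)=0$. We will find a nonconstant arc through $o$ along which $L$ is trivial.

Take a smooth model over $\Lambda$. The completion of $\Lambda$ at $o$ is $W[[t]]$, so we get a line bundle on $U_{R[[t]]}$ that is trivial on $(t=0)$. Extend it to $X_{R[[t]]}$. Twisting by a line bundle pulled back from $X$, we make the extension trivial on $(t=0)$ as well. Its restrictions to the infinitesimal neighborhoods of $(t=0)$ define a class in $E(t)$. Using the notation of (\ref{versal.prop}), write this class as $e(\lambda)$. Note that $\sum a_i\leq\ell$. Set $N:=2a+1$.

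Let $V$ be the $\tau$-adic completion of the perfection of $k[[\tau]]$, and let $I\subset W(V)$ be the ideal generated by $[\tau^{1/p^N}]$. Then $W(V)$ is complete both $p$-adically and $I$-adically, and each $\Lambda^{(n)}:=W(V)/I^n$ is $p$-torsion free. Power series over $W$ can be evaluated at elements of $I$.
\medskip

{\it Claim \ref{dim.prop}.3.} Let $s,y\in I^{\oplus g}$ satisfy $\rho(s)\equiv y\bmod p^N$. Then there is an $s'\in I^{\oplus g}$ with $\rho(s')=y$ and $s'\equiv s\bmod p^{a+1}$. If $y=0$, then $p^{N-a_i}$ divides $s_i$ for every $i$.
\medskip

This is Newton's method. Suppose that $y-\rho(s)$ has entries in $p^nI$, where $n\geq N$; for $n=N$ this holds since $W(V)/I$ is $p$-torsion free. By (\ref{versal.prop}.3), $\delta:=J(s)^{-1}(y-\rho(s))$ has entries in $p^{n-a}I$. So $y-\rho(s+\delta)$ has entries in $p^{2n-2a}I\subset p^{n+1}I$. Iteration gives $s'$.

Now let $y=0$. If $s'$ has entries in $I^n$, then $\Delta s'$ has entries in $I^{2n}$, and hence so does $s'$. Thus $s'=0$ and $p^{a+1}$ divides $s$. It follows that $\Delta s\equiv\rho(s)\equiv0\bmod p^N$, which proves the claim.
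\medskip

{\it Choice of the arc.} Introduce variables $\sigma_{ij}$ for $1\leq i\leq g$ and $0\leq j<N$, and set $\Phi:=k[[t,\sigma]]$. In $W_N(\Phi)$ consider the Witt vectors $s_i=(\sigma_{i0},\dots,\sigma_{i,N-1})$ and $[t_j]$. The Witt components of
$$
\rho_i(s)-\lambda_i([t])\qquad (1\leq i\leq g)
$$
are $gN$ elements of the maximal ideal of $\Phi$. Let $\Psi$ be the quotient of $\Phi$ by them. By Krull's theorem, $\dim\Psi\geq d$.

An {\it arc} is a local $k$-algebra map $\gamma:\Psi\to k[[\tau]]$. Extending the Witt vectors $\gamma(s_i)$ by zeros, we get from an arc two vectors $s$ and $y:=\lambda([\gamma t])$ as in (\ref{dim.prop}.3). If $\gamma t=0$, then the claim shows that $\gamma(\sigma_{ij})=0$ for $j<N-a_i$. In a complete local $k$-algebra with residue field $k$, an element killed by all arcs is nilpotent. Therefore
$$
\dim\Psi/(t)\leq\textstyle\sum a_i\leq\ell<d\leq\dim\Psi.
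$$
So some $t_j$ is not nilpotent in $\Psi$, and there is an arc $\gamma$ with $\gamma t\neq0$. By (\ref{dim.prop}.3), we can write $\lambda([\gamma t])=\rho(s')$ with $s'\in I^{\oplus g}$.
\medskip

{\it Triviality along the arc.} The substitution $t\mapsto\gamma t$ defines a map $A\to V$. The composite $\Lambda\to W(A)\to W(V)$ agrees with the map $\Lambda\to W[[t]]\to W(V)$ given by $t\mapsto[\gamma t]$. Indeed, they agree modulo $p$ and on the coordinates, and $\Lambda$ is formally \'etale over $W[t]$.

Modulo $I^n$, the second map factors through $W[t]/(t)^n$. So the pull-back of our line bundle to $X\times_W\Spec\Lambda^{(n)}$ is given by $e(\lambda([\gamma t]))=e(\rho(s'))$. This is trivial by (\ref{versal.prop}.2). Hence $L$ is trivial on $U_{\Lambda^{(n)}}$ for every $n$.

The rings $R_{\Lambda^{(n)}}$ are local and flat over $R$, the transition maps are onto, and their inverse limit is $R_V$. Since units lift, the trivializations can be chosen compatibly. By (\ref{triv.lem}) they give a homomorphism $C(L)\to R_V$, so $L$ is trivial on $U_V$.

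Thus $\Spec V$ maps into $f^{-1}(0)$. By (\ref{closed.thm}) and our assumption, the latter is a finite set of closed points. This contradicts $\gamma t\neq0$. \qed

\begin{cor}\label{basic.cor}
If $H^1(U,\cO_U)$ has finite length $\ell$, then $\bP_R$ has at most $\ell$ moduli. If $R$ is normal of dimension $2$, with resolution $X$, then $\bP_R$ has at most $\length H^1(X,\cO_X)$ moduli.
\end{cor}

Proof. In the first case take $X=U$. In the second case, a resolution that is an isomorphism over $U$ exists by \cite{Lip78}, and $H^1(X,\cO_X)$ has finite length. Since $R$ is excellent, $R\to R[[t]]$ is a regular homomorphism. So $X_{R[[t]]}$ is regular, and (\ref{dim.prop}.2) holds. \qed

\section{A representability criterion}

The following is an analog of Murre's criterion \cite{Mur64} for perfect schemes. The construction of the identity component is a standard argument from the theory of groups of finite Morley rank.

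\begin{thm}\label{criterion.thm}
Let $k$ be algebraically closed and $F$ an \'etale sheaf of abelian groups on perfect $k$-algebras. Assume that
\begin{enumerate}
\item $F$ commutes with filtered colimits,
\item $f^{-1}(0)\subset T$ is a closed subscheme for every pfp scheme $T$ and every $f\in F(T)$, and
\item $F$ has at most $D$ moduli.
\end{enumerate}
Then $F$ is a perfect locally algebraic group of dimension $\leq D$.
\end{thm}

Proof. By (2), two sections of $F$ over a pfp scheme agree if they agree on $k$-points. Also, for $f\in F(T)$, the image $S:=f(T(k))\subset F(k)$ is the quotient of $T(k)$ by a closed equivalence relation. So $S$ is a constructible set (\ref{constr.say}), and by (2) this structure does not depend on the presentation. Some locally closed subscheme of $T$ of dimension $\dim S$ maps to $S$ with finite fibers, so $\dim S\leq D$.
\medskip

{\it Claim \ref{criterion.thm}.4.} Let $T$ be irreducible and $S_1\subset S$ constructible with $\dim S_1=\dim S$. Then $f^{-1}(S_1)$ is dense in $T$.
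\medskip

The local dimension of $f^{-1}(f(z))$ at $z$ is upper semicontinuous in $z$, by Chevalley's theorem applied to $T\times_FT\to T$ along the diagonal. Let $r$ be its minimum. This value is attained on a dense open set, so $\dim T\leq\dim S+r$. On the other hand, $\dim f^{-1}(S_1)\geq\dim S_1+r$. The claim follows.
\medskip

{\it The identity component.} Let $\mathcal S$ be the collection of those images of irreducible pfp schemes that contain $0$. It is closed under sums and negatives. Choose $S\in\mathcal S$ of maximal dimension. Let $S'\in\mathcal S$ and $x\in S'$. Both $S$ and $x+S$ are subsets of $S+S'$ of full dimension, so they meet by (\ref{criterion.thm}.4). Hence $x\in S-S$.

Thus $F^0:=S-S$ contains every member of $\mathcal S$. In particular it is a subgroup, and the image of any connected pfp scheme lies in a single coset of $F^0$. The group law of $F^0$ is constructible by (2). By (\ref{constr.say}) we can identify $F^0$ with $Q(k)$, where $Q$ is the perfection of an algebraic group of dimension $\leq D$.

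Take $f:T\to F$ with image $F^0$. The induced map $T(k)\to Q(k)$ is constructible. So there is a locally closed $T'\subset T$ on which it is a finite \'etale morphism onto a nonempty open set $Q'\subset Q$. The two pull-backs of $f$ to $T'\times_{Q'}T'$ agree on $k$-points, so $f$ descends to $Q'$. Its translates glue to a map $\iota:Q\to F$ that induces the given identification on $k$-points. By (2), $\iota$ is an injective homomorphism.
\medskip

{\it Claim \ref{criterion.thm}.5.} Let $T$ be a pfp scheme. If $f\in F(T)$ maps $T(k)$ into $F^0$, then $f$ factors through $\iota$.
\medskip

The fiber product $\Gamma(f):=T\times_FQ$ is closed in $T\times Q$, and $\Gamma(f)\to T$ is a surjective monomorphism. Suppose first that $T$ is normal and irreducible. Exactly one irreducible component $\Gamma_1(f)$ dominates $T$. By Zariski's main theorem it maps isomorphically onto an open set $T_1\subset T$.

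Apply the same to $\tilde f(z,z'):=f(z)-f(z')$ on $T\times T$. The component $\Gamma_1(\tilde f)$ contains the graph of $\tilde f$ over $T_1\times T_1$. So it contains $(z,z,0)$ for all $z\in T_1$ and, being closed, for all $z\in T$. Thus $\tilde f$ factors through $Q$ in a neighborhood of the diagonal. Fixing $z'$, we see that $f$ factors through $Q$ near $z'$. Since $z'$ is arbitrary, the claim holds for normal $T$.

In general, the normalization of $T$ now lifts to a surjection onto $\Gamma(f)$. So $\Gamma(f)\to T$ is universally closed. It is then a universal homeomorphism, hence an isomorphism by (\ref{perf.say}.2).
\medskip

By (1), every section of $F$ over an affine scheme comes from a pfp scheme. So (\ref{criterion.thm}.5) shows that $F$ is the disjoint union of the translates of $Q$, indexed by $F(k)/F^0$. \qed

\section{Seminormality}

Let $k$ again be any perfect field. The closed points $x\in U$ correspond to the primes of $R$ with 1-dimensional quotient. The residue field at $x$ is the fraction field of a complete DVR $O_x$ that is finite over $R$. Let $\pi_x$ be a uniformizer of $O_x$.

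\begin{say}[Conductor squares]\label{milnor.say}
Let $\nu:U'\to U$ be a finite modification centered at finitely many closed points (\ref{punct.say}), with conductor subschemes $C\subset U$ and $C'\subset U'$. Some non-zerodivisor of $R$ multiplies $\nu_*\cO_{U'}$ into $\cO_U$. So $R':=H^0(U',\cO_{U'})$ is finite over $R$. It is a product of complete local rings $R'_i$ of depth $\geq2$, and $U'$ is the disjoint union of their punctured spectra.

The conductor square is preserved by flat base change $R\to B$. Gluing along it gives an exact sequence, functorial in $B$,
$$
(R'\otimes_RB)^\times\times\cO(C_B)^\times\to\cO(C'_B)^\times\to\Pic(U_B)\to\Pic(U'_B)\times\Pic(C_B).
\eqno{(\ref{milnor.say}.1)}
$$
\end{say}

\begin{say}\label{duality.say}
Write $R$ as a quotient of a regular local ring $S$ of dimension $n$, and set $\mathcal E:=\Ext^{n-2}_S(R,S)$. By local duality, $\dim\mathcal E\leq2$, and the 2-dimensional components of $\Supp\mathcal E$ correspond to the associated primes $\fp$ of $R$ with $\dim R/\fp=2$. Furthermore, a closed point of $U$ lies in $\Supp\mathcal E$ iff it has depth 1.

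Since $\mathcal E$ is dual to $H^2_\fm(R)=H^1(U,\cO_U)$, the latter has finite length iff all closed points of $U$ have depth $\geq2$.
\end{say}

\begin{lem}\label{structure.lem}
Assume that $U$ is punctually seminormal at every closed point. Then there is a modification as in (\ref{milnor.say}) such that
\begin{enumerate}
\item $C$ and $C'$ are reduced, and
\item each $R'_i$ is either normal of dimension $2$, or $H^2_\fm(R'_i)$ has finite length.
\end{enumerate}
\end{lem}

Proof. By (\ref{punct.say}.2), every associated prime $\fp$ of the nilradical of $R$ has $\dim R/\fp\geq3$. So, if $\fp$ is an associated prime of $R$ with $\dim R/\fp=2$, then $R_\fp$ is a field. The regular locus is open, hence all but finitely many closed points of $V(\fp)\cap U$ are regular. By (\ref{duality.say}) and (\ref{punct.say}.1), the set $\Sigma$ of closed points where $U$ is not punctually normal is finite.

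Let $U'$ be the relative normalization of $\Sigma\subset U$. It is finite over $U$ by (\ref{punct.say}.3), and it is punctually normal at every closed point.

Let $x\in\Sigma$, and let $\mathfrak r$ be the radical of the conductor in $(\nu_*\cO_{U'})_x$. Then $\cO_{U,x}+\mathfrak r$ is a local punctual modification with the same residue field, so it equals $\cO_{U,x}$. Thus $\mathfrak r$ is contained in the conductor. This proves (1).

By (\ref{punct.say}.1), each closed point of $U'$ is either regular of dimension 1 or has depth $\geq2$. If all closed points of the punctured spectrum of $R'_i$ are of the second kind, apply (\ref{duality.say}). Otherwise $R'_i$ has a 2-dimensional irreducible component. Every closed point of $U'$ on it has depth 1, so it is regular and lies on no other component. The punctured spectrum of $R'_i$ is connected, since $\depth R'_i\geq2$. So it is regular of dimension 1, and $R'_i$ is normal. \qed

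\begin{prop}\label{bounded.prop}
Let $k$ be algebraically closed. If $R$ has a modification as in (\ref{structure.lem}), then $\bP_R$ has at most $D$ moduli for some $D$.
\end{prop}

Proof. By (\ref{models.cor}), (\ref{closed.thm}), (\ref{basic.cor}) and (\ref{criterion.thm}), the sheaf $\bP':=\prod_i\bP_{R'_i}$ is a perfect locally algebraic group.

The map $R'\to\prod_{y\in C'}O_y$ is finite and onto over $U$. So its image contains $\prod_y\pi_y^cO_y$ for some $c\geq1$. Units lift along surjections of semilocal rings, hence
$$
\textstyle\prod_{y\in C'}(1+\pi_y^cO_y)\subset\mbox{image of }R'^\times.
\eqno{(\ref{bounded.prop}.1)}
$$
We show that $D:=\dim\bP'+c\cdot\#C'$ works. Let $f:T\to\bP_R$ have finite fibers. Replace $T$ by a fiber of $T\to\bP'$ of largest dimension, and translate. It remains to prove that $\dim T\leq c\cdot\#C'$ when $\nu^*f=0$.

We may assume that $T$ is a chart, that $f$ is given by a line bundle $L$, and that $\nu^*L$ is trivial. By (\ref{models.cor}) the same holds for a smooth model over some $\Lambda$. By (\ref{structure.lem}.1),
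$$
\cO(C_\Lambda)=\textstyle\prod_{x\in C}(O_x)_\Lambda[1/\pi_x]
\quad\mbox{and}\quad
\cO(C'_\Lambda)=\prod_{y\in C'}(O_y)_\Lambda[1/\pi_y].
$$
The ring $(O_x)_\Lambda$ is regular and its Picard group is $\Pic(\Lambda/p\Lambda)$. So, after shrinking $T$, the bundle $L$ is also trivial on $C_\Lambda$.

By (\ref{milnor.say}.1), $L$ then comes from a unit on $C'_\Lambda$. Each $\pi_y$ is a prime element of $(O_y)_\Lambda$, so this unit has the form $(\pi_y^{n_y}u_y)_y$ with $u_y\in(O_y)_\Lambda^\times$. The residues $u_y\bmod\pi_y^c$ define a morphism from $T$ to the perfect affine space of dimension $c\cdot\#C'$ whose $k$-points are $\prod_yO_y/\pi_y^c$. By (\ref{bounded.prop}.1), $f$ is constant on the $k$-points of each of its fibers. So these fibers are finite. \qed

\begin{prop}\label{unbounded.prop}
Suppose that $U$ is not punctually seminormal at a closed point $x$. Then, for every $n$, the perfect affine $n$-space has a map to $\bP_R$ that sends the origin to $0$ and is injective on $\bar k$-points.
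\end{prop}

Proof. Set $\cO:=\cO_{U,x}$ and $K:=k(x)$. Let $(\cO',\fm')$ be a nontrivial local punctual modification of $\cO$ with residue field $K$. Take the largest $r\geq1$ such that $\fm'^r\not\subset\cO$, and pick $b\in\fm'^r\setminus\cO$. Then $\fm'b\subset\fm_x$. So $\cO+\cO b$ is a ring with conductor $\fm_x$. It defines a modification $U'\to U$ with $C=\Spec K$ and $C'=\Spec K[\varepsilon]$, where $\varepsilon^2=0$.

Since $R'$ is finite over $R$, its image in $K[\varepsilon]$ lies in $O_x+\pi_x^{-c}O_x\varepsilon$ for some $c\geq0$. Let $A$ be the perfection of $k[t_1,\dots,t_n]$ and set
$$
\beta(t):=\textstyle\sum_{j=1}^n[t_j]\,\pi_x^{-c-j}\in K\otimes_RR_A.
$$
By (\ref{milnor.say}.1), the unit $1+\beta(t)\varepsilon$ defines a line bundle on $U_A$. Suppose that its fibers at two $\bar k$-points $z,z'$ are isomorphic. Then (\ref{milnor.say}.1) gives $\beta(z)-\beta(z')=u_1/u_0$, where $u_0+u_1\varepsilon$ is the image of a unit of $R'\otimes_RR_{\bar k}$. So
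$$
\beta(z)-\beta(z')\in\pi_x^{-c}\,(O_x\otimes_RR_{\bar k}).
$$
The ring $O_x\otimes_RR_{\bar k}$ is a product of DVRs with uniformizer $\pi_x$, and $[z_j]-[z'_j]$ is a unit if $z_j\neq z'_j$. Looking at the order of the pole shows that $z=z'$. \qed

\begin{say}[Proof of Theorem \ref{main.thm} and Corollary \ref{main.cor}]
Clearly (2) implies (1). If (1) holds, then $\bP_R$ is locally pfp by (\ref{models.cor}) and (\ref{perf.say}.3). So $0$ has a finite dimensional open neighborhood, and (\ref{unbounded.prop}) gives (3).

Assume (3) and choose $R'$ as in (\ref{structure.lem}). The homomorphism $R\to R_{\bar k}$ is regular and $\fm R_{\bar k}$ is the maximal ideal. So the conclusions of (\ref{structure.lem}) also hold for $R_{\bar k}\subset R'\otimes_RR_{\bar k}$. By (\ref{models.cor}), (\ref{closed.thm}), (\ref{bounded.prop}) and (\ref{criterion.thm}), the restriction of $\bP_R$ to $\bar k$-algebras is a perfect locally algebraic group.

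To descend to $k$, let $Q$ be one of its connected components. It is the perfection of a quasi-projective variety. By (\ref{models.cor}), $Q$ and its map to $\bP_R$ are defined over a finite Galois extension $k'/k$. Let $T$ be a pfp scheme over $k'$ with a map to $\bP_R$. The fiber product of $T$ and $Q$ over $\bP_R\times_kk'$ is a scheme by (\ref{closed.thm}). Its projection to $T$ is an open and closed immersion, since this holds over $\bar k$.

So the union of the Galois conjugates of $Q$ is an open and closed subsheaf of $\bP_R\times_kk'$. It is Galois stable and quasi-projective, hence it descends to a pfp scheme over $k$. These pieces partition $\bP_R$, proving (2).

If $H^1(U,\cO_U)$ has finite length, then (3) holds by (\ref{duality.say}). The bound on the dimension follows from (\ref{basic.cor}) and (\ref{criterion.thm}), applied over $\bar k$.

A normal ring satisfies (3), and in dimensions $\geq3$ all closed points of $U$ have depth $\geq2$. This gives (\ref{main.cor}.1). Next, (\ref{main.cor}.2) follows from (\ref{punct.say}.4), since $R$ is punctually normal at $\fm$. Finally, if $\depth R\geq3$ then $\dim\bP_R=0$, which gives (\ref{main.cor}.3). \qed
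\end{say}

\begin{exmp}
Let $k$ be algebraically closed and fix $n\geq1$. Set $f:=x(x-p^n)$ and $R:=W[[x,y]]/(y(y-f))$. Then $U$ is obtained by gluing two copies of the punctured spectrum of $W[[x]]$ at the two points $x=0$ and $x=p^n$. It is seminormal, so $\bP_R$ is representable, although $R$ is not normal and $H^1(U,\cO_U)$ has infinite length. By (\ref{milnor.say}.1),
$$
\Pic(U)\cong\bZ^2\times W_n(k)^\times.
$$
By contrast, for $R=W[[x,y]]/(y^2-x^3)$ the functor $\bP_R$ is not representable.
\end{exmp}

\section{Perfect schemes}\label{perf.sec}

\begin{say}\label{perf.say}
We use the following results of \cite[Secs.3--4]{BS17}. Open covers and proper surjections are $v$-covers.
\begin{enumerate}
\item On perfect schemes, $\cO$ is a $v$-sheaf with no higher $v$-cohomology on affine schemes, and vector bundles satisfy $v$-descent. In particular, affine perfect schemes are $v$-sheaves.
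\item A universal homeomorphism of perfect schemes is an isomorphism.
\item A perfect $k$-scheme is locally pfp iff its functor of points commutes with filtered colimits of perfect $k$-algebras.
\end{enumerate}
\end{say}

\begin{say}\label{constr.say}
Let $k$ be algebraically closed. The quotient of a constructible set by a constructible equivalence relation is again constructible (elimination of imaginaries). A map with constructible graph is, on the pieces of a suitable finite stratification, a morphism of perfect schemes. A constructible group is constructibly isomorphic to the group of $k$-points of an algebraic group. The last result is due to Weil, van den Dries and Hrushovski. For all three see \cite[Secs.3.2 and 7.4]{Mar02}.
\end{say}

\section{Punctual normality}\label{punct.sec}

\begin{say}\label{punct.say}
Let $Y$ be a Noetherian scheme and $Z\subset Y$ closed and nowhere dense. A {\it finite modification centered at $Z$} is a finite morphism $Y'\to Y$ that is an isomorphism over $Y\setminus Z$, where $Y'$ has no associated point above $Z$. The limit of all of them is the {\it relative normalization} of $Z\subset Y$. We use the following results of \cite{Kol16a}.
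\begin{enumerate}
\item A local ring of positive dimension is punctually normal iff it is a DVR or has depth $\geq2$ (Lemma 6).
\item The nilradical of a punctually seminormal local ring is zero or has depth $\geq2$ (Claim 24.5).
\item Let $Y$ be Nagata, and assume that $Z\cap\Supp J$ has codimension $\geq2$ in $\Supp J$ for every nonzero nilpotent ideal $J$. Then the relative normalization is finite (Proposition 25).
\item If $Y$ has no isolated points, then it is seminormal iff it is punctually seminormal at every non-generic point (Propositions 5 and 10).
\end{enumerate}
\end{say}

\section{Open problems}

When $H^1(U,\cO_U)$ has finite length and $k=\bar k$, the proof of (\ref{dim.prop}) bounds $\dim\bP_R$ by the length of the submodule $H'$ defined in (\ref{formal.say}).

\begin{ques}
Is $\dim\bP_R$ equal to the length of $H'$?
\end{ques}

\begin{ques}
If (\ref{main.thm}.3) fails, is $\bP_R$ still a filtered union of perfect locally algebraic subgroups?
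\end{ques}

\begin{ques}
Is there a version of Theorem \ref{main.thm} for imperfect residue fields, with relatively perfect algebras as test objects?
\end{ques}

\begin{thebibliography}{Kol16b}

\bibitem[AM77]{AM77} M.~Artin and B.~Mazur, \emph{Formal groups arising from algebraic varieties}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977), 87--131.

\bibitem[B\v{C}22]{BC22} A.~Bouthier and K.~\v{C}esnavi\v{c}ius, \emph{Torsors on loop groups and the Hitchin fibration}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{55} (2022), 791--864.

\bibitem[BL95]{BL95} A.~Beauville and Y.~Laszlo, \emph{Un lemme de descente}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{320} (1995), 335--340.

\bibitem[Bou78]{Bou78} J.-F.~Boutot, \emph{Sch\'ema de Picard local}, Lecture Notes in Math. 632, Springer, 1978.

\bibitem[BS17]{BS17} B.~Bhatt and P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. \textbf{209} (2017), 329--423.

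\bibitem[dJ96]{dJ96} A.~J.~de~Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[DL99]{DL99} J.~Denef and F.~Loeser, \emph{Germs of arcs on singular algebraic varieties and motivic integration}, Invent. Math. \textbf{135} (1999), 201--232.

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, quatri\`eme partie}, Publ. Math. IH\'ES \textbf{32} (1967).

\bibitem[Elk73]{Elk73} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{6} (1973), 553--603.

\bibitem[GR03]{GR03} O.~Gabber and L.~Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem[Kol16a]{Kol16a} J.~Koll\'ar, \emph{Variants of normality for Noetherian schemes}, Pure Appl. Math. Q. \textbf{12} (2016), 1--31. Numbering as in the arXiv version of 2015.

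\bibitem[Kol16b]{Kol16b} J.~Koll\'ar, \emph{Maps between local Picard groups}, Algebr. Geom. \textbf{3} (2016), 461--495. Numbering as in arXiv:1407.5108.

\bibitem[Lip74]{Lip74} J.~Lipman, \emph{Picard schemes of formal schemes; application to rings with discrete divisor class group}, in: Lecture Notes in Math. 412, Springer, 1974.

\bibitem[Lip76]{Lip76} J.~Lipman, \emph{The Picard group of a scheme over an Artin ring}, Publ. Math. IH\'ES \textbf{46} (1976), 15--86.

\bibitem[Lip78]{Lip78} J.~Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. (2) \textbf{107} (1978), 151--207.

\bibitem[Mar02]{Mar02} D.~Marker, \emph{Model theory: an introduction}, Graduate Texts in Math. 217, Springer, 2002.

\bibitem[Mum61]{Mum61} D.~Mumford, \emph{The topology of normal singularities of an algebraic surface and a criterion for simplicity}, Publ. Math. IH\'ES \textbf{9} (1961), 5--22.

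\bibitem[Mur64]{Mur64} J.~P.~Murre, \emph{On contravariant functors from the category of preschemes over a field into the category of abelian groups}, Publ. Math. IH\'ES \textbf{23} (1964), 5--43.

\bibitem[Ser59]{Ser59} J.-P.~Serre, \emph{Groupes alg\'ebriques et corps de classes}, Hermann, 1959.

\bibitem[Ser60]{Ser60} J.-P.~Serre, \emph{Groupes proalg\'ebriques}, Publ. Math. IH\'ES \textbf{7} (1960).

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968; new edition arXiv:math/0511279.

\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{Stacks Project}, stacks.math.columbia.edu.

\bibitem[Suz22]{Suz22} T.~Suzuki, \emph{Class field theory, Hasse principles and Picard--Brauer duality for two-dimensional local rings}, arXiv:2210.01396.

\end{thebibliography}

\end{document}
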